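\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=25mm]{geometry}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}
\newcommand{\G}{\mathcal G}
\newcommand{\negl}{O(\omega^{-\infty})}
\begin{document}

\begin{center}
{\bf \Large A Spectral Determinant for Periodic Rays with\\[1mm] Both Creeping and Edge Diffraction}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{8mm}

\noindent{\bf Abstract} -
The diffractive spectral determinant is extended to periodic rays which creep along a curved wall and are diffracted at its edges. For every strictly convex Dirichlet obstacle in the plane with analytic sides and at least one edge, the zeros of the new determinant are proved to give all high-energy resonances, with their multiplicities, in any region $\Im k\ge-\Lambda(\Re k)^{1/3}$.

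\vspace{24pt}

Periodic orbit theory$^1$ describes a quantum spectrum in terms of closed rays. Vattay, Wirzba and Rosenqvist$^2$ enlarged it by the rays of Keller's Geometric Theory of Diffraction$^3$. Their spectral determinant weights each diffractive cycle by a product of propagators and of creeping or edge diffraction constants. Later work has mostly treated the two mechanisms separately.

For creeping, the cycle weights of disk systems have been derived from the multiple scattering determinant$^4$. Smooth strictly convex obstacles are known to have a resonance-free region $\Im k>-c|k|^{1/3}$ at high energy$^{5,6,7}$. Under a pinching condition on the curvature their first resonances form bands which obey a Weyl law$^8$. For edges, there are uniform approximations near optical boundaries$^9$ and rigorous trace formulas$^{10}$. Resonances on logarithmic curves have been established when an edge is joined by a straight ray to a wall$^{11}$ or to another edge$^{12}$.

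These results do not cover a lens, a Reuleaux triangle, or any other strictly convex obstacle with edges. Every periodic ray of such an obstacle creeps into an edge and creeps out again. The Dirichlet edge constant vanishes at grazing incidence, so the product rule of Ref.~2, taken literally, gives all these cycles the weight zero. Hybrid constants for the conversion between creeping and edge waves are known at a formal level from the work of Albertsen and Christiansen$^{13}$, and our lowest coupling constant is of that kind. Such constants do not suffice for the spectrum. At leading order the coupling factorizes in the mode numbers, so the resonances of the higher modes depend on what remains after cancellations.

Here we construct a determinant which accounts for these cancellations for any number of modes, and we prove that it locates the individual resonances. No pinching, symmetry or genericity is assumed. To our knowledge no such theorem was available for these obstacles, even for the first string of resonances.

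Let $\mathcal O\subset\mathbb R^2$ be compact and convex. Its boundary consists of $Q\ge1$ sides of lengths $L_j$, each real analytic with curvature $\kappa>0$ up to and including its end points. At each of the $Q$ edges the tangent turns by an angle $\delta\in(0,\pi)$, which may depend on the edge. The resonances are the poles of the continuation, from $\Im k>0$, of the Dirichlet resolvent $R(k)=(-\nabla^2-k^2)^{-1}$ on $\Omega=\mathbb R^2\setminus\mathcal O$. The multiplicity of a pole is the rank of $\oint R(k)\,2k\,dk$ around it.

Each side has two {\em ends} $e,\bar e$, and two ends meet at each edge. A {\em channel} is a pair $\sigma=(e,l)$ of an end and a mode number $l\ge1$, and $\bar\sigma=(\bar e,l)$. We put $\mu=e^{i\pi/3}$ and denote the zeros of the Airy function by $-a_1>-a_2>\dots$. The determinant has two ingredients.

{\bf a,} Creeping along the side $j$ in the mode $l$ gives the factor $e^{i\Phi_\sigma}$, where
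\begin{equation}
\Phi_\sigma=kL_j+2^{-1/3}\mu a_lk^{1/3}\int_0^{L_j}\kappa^{2/3}ds .
\end{equation}
This factor is of order one on the curve $\Im k=-\gamma_{j,l}(\Re k)^{1/3}$, with
\begin{equation}
\gamma_{j,l}=\frac{\sqrt3\,a_l}{2^{4/3}L_j}\int_0^{L_j}\kappa^{2/3}ds .
\end{equation}

{\bf b,} For an edge put $\beta=\pi+\delta$ and $\nu=\pi/\beta$. With angles measured from one face, Keller's constant is
\[
D(\theta,\theta')=\frac{\nu\sin\pi\nu}{\cos\pi\nu-\cos\nu(\theta-\theta')}-\frac{\nu\sin\pi\nu}{\cos\pi\nu-\cos\nu(\theta+\theta')} .
\]
For ends $e,e'$ at this edge we define
\begin{equation}
\G_{(e,l),(e',m)}=\int_0^\infty\tau^{2l+2m-2}\,\Gamma_{ee'}(\tau)\,d\tau,\qquad
\Gamma_{ee'}=\begin{cases}\sinh\tau\delta/\sinh\tau\beta,&e=e',\\ \sinh\tau\pi/\sinh\tau\beta,&e\ne e',\end{cases}
\label{G}
\end{equation}
and we set $\G_{\sigma\sigma'}=0$ for ends at different edges. For small $\alpha,\alpha'$ the integral $4\int_0^\infty\sinh\tau\alpha\,\sinh\tau\alpha'\,\Gamma_{ee'}d\tau$ equals $D(\alpha,\alpha')$ if $e=e'$, and $D(\alpha,\beta-\alpha')$ otherwise. The numbers $4\G_{\sigma\sigma'}$ are therefore the odd derivatives of Keller's constant at grazing incidence. A mode is coupled to the edge by
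\begin{equation}
d_\sigma=\Big(\frac{2i\kappa_e}{k}\Big)^{1/2}\,\frac{\prod_{m<l}(a_l-a_m)}{(2l-1)!}\,(-\mu q_e^2)^{l-1},\qquad q_e=\Big(\frac{2\kappa_e}{k}\Big)^{1/3},
\label{d}
\end{equation}
where $\kappa_e$ is the curvature at the end $e$.

Let $H(l,m)$ be the principal minor of $\G$ on the first $l$ modes of one end and the first $m$ modes of the other end at the same edge, with $H(0,0)=1$. Then
\begin{equation}
H(l,m)\neq0\qquad\mbox{for all } l,m\ge0 \mbox{ and all }\delta\in(0,\pi).
\label{H}
\end{equation}
Indeed, $H(l,m)$ is the determinant of the quadratic form
$\int\tau^2[(P_1^2+P_2^2)\Gamma_{ee}+2P_1P_2\Gamma_{ee'}]d\tau$
on pairs of real polynomials in $\tau^2$ of degrees less than $l$ and $m$. Say $l\ge m$. The form is positive definite on the $l$-dimensional subspace $P_2=0$. Since $\Gamma_{ee}<\Gamma_{ee'}$, it is negative definite on the $m$-dimensional subspace $P_1=-P_2$. Hence it is nondegenerate.

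Keeping the modes $l\le p$, we define the $2Qp\times2Qp$ determinant
\begin{equation}
\Delta_p(k)=\det\big(\delta_{\sigma\sigma'}-t_\sigma\,\G_{\bar\sigma\sigma'}\big),\qquad t_\sigma=d_\sigma d_{\bar\sigma}\,e^{i\Phi_\sigma}.
\label{Delta}
\end{equation}
For large real $k$ it has a cycle expansion of the form introduced in Ref.~2,
\[
\Delta_p=\exp\Big(-\sum_{\rm cycles}\ \sum_{r\ge1}\frac1r\Big[\prod_m t_{\sigma_m}\G_{\bar\sigma_m\sigma_{m+1}}\Big]^r\Big).
\]
The primitive cycles run along the boundary, carry a mode number on each side, and either continue or turn back at each edge.

\medskip
\noindent{\bf Theorem.} {\em Let $p\ge1$ and $0<\Lambda<\min_j\gamma_{j,p+1}$. Let $Z_\varrho$ be the union of the open disks of radius $\varrho$ around the zeros of $\Delta_p$. For every sufficiently small $\varrho>0$ there is an $\omega_0$ such that all resonances in the region
\[
\Re k>\omega_0,\qquad-\Lambda(\Re k)^{1/3}\le\Im k\le0
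\]
lie in $Z_\varrho$. Each component of $Z_\varrho$ which meets this region has diameter $O(\varrho)$ and contains as many resonances as zeros of $\Delta_p$, both counted with multiplicity. The resonances in the region lie within a bounded distance of the curves
\begin{equation}
\Im k=-\gamma_{j,l}(\Re k)^{1/3}-\frac{4l-1}{3L_j}\log\Re k .
\label{curves}
\end{equation}
Conversely, if $\gamma_{j,l}<\Lambda$, every point of this curve with large $\Re k$ is within a bounded distance of a resonance.}
\medskip

Since $\gamma_{j,p}\to\infty$ as $p\to\infty$, every $\Lambda$ is covered. In particular the optimal constant of the resonance-free region is $\min_j\gamma_{j,1}$. It is set by the side with the smallest mean of $\kappa^{2/3}$, however small the angles $\delta$ are.

The proof occupies steps {\bf c} to {\bf i}. The main difficulty is that a creeping mode can be amplified by a factor $\exp(c|k|^{1/3})$ along part of a side, which would swamp the errors of any asymptotic series. We remove this amplification by a complex deformation of the sides. We then show that a solution is controlled by its mode amplitudes, compute how an edge couples these amplitudes, and reduce the problem to a finite matrix.

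\medskip
{\bf c,} We first pass to complex coordinates. Scaling up to a smooth boundary is due to Sj\"ostrand and Zworski$^{14}$, and the angle $\pi/3$ to Harg\'e and Lebeau$^7$. Because of the edges we justify the scaling directly.

Let $n$ be the distance from $\mathcal O$. The normals at the ends cut $\Omega$ into {\em strips} and {\em fans}. A strip has coordinates $(s,n)$, with $s$ the arc length. A fan has polar coordinates $(n,\theta)$, $\pi/2<\theta<\pi/2+\delta$, with $\theta$ measured from the tangent to one face. Replacing $s$ by $z(s)$ and $n$ by $N(n)$ turns the Helmholtz form on $H^1_0(\Omega)$ into the symmetric bilinear form
\begin{align}
B(u,w)={}&\sum_{\rm strips}\iint\Big[\frac{z'J}{N'}u_nw_n+\frac{N'}{z'J}u_sw_s-k^2z'N'J\,uw\Big]ds\,dn\nonumber\\
&+\sum_{\rm fans}\iint\Big[\frac{N}{N'}u_nw_n+\frac{N'}{N}u_\theta w_\theta-k^2NN'\,uw\Big]d\theta\,dn,
\label{B}
\end{align}
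where $J=1+\kappa(z)N$. On each side $z$ is a smooth complex path from $0$ to $L_j$, close to the identity in $C^1$. The function $N$ is $C^2$ with $N(0)=0$. Its derivative takes values in the segment $[1,\mu]$ and is constant for large $n$. We regard $B=B(k)$ as an operator from $H_0^1$ to its dual.

The coefficients of the derivative terms have positive real parts. For $\arg k$ near $\pi/3$ so do those of $uw$, and $B(k)$ is invertible. If $N'=\mu$ for large $n$ and $-\pi/15<\arg k<2\pi/5$, the coefficients of $uw$ still have positive real parts for large $n$. Then $B(k)$ is a coercive operator plus a compact one, hence Fredholm of index zero.

We use the following standard facts$^{15}$ about such a holomorphic family. The points where it is not invertible, called characteristic values, are discrete. Suppose it is bordered holomorphically by finitely many rows and columns so as to become invertible (a Grushin problem). Then the characteristic values are, with multiplicity, the zeros of the determinant of the finite corner block of the inverse.

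\medskip
\noindent{\bf Lemma 1.} {\em For $N=\mu n$ and any such $z$, the characteristic values in this sector are the resonances, with the same multiplicities.}

\smallskip
\noindent{\em Proof.} We use the invariance argument of Aguilar and Combes$^{16}$. Let $F(z,N)$ depend holomorphically on the paths, in the supremum norm of their derivatives, and be unchanged by real reparametrizations. Differentiate $F(z\circ({\rm id}+t\eta),N)$ at $t=0$, where $\eta$ is real and vanishes at the end points. The derivative of $F$ in the direction $z'\eta$ is zero. By complex linearity it is zero for complex $\eta$ as well. The same holds for $N$. So $F$ is locally constant along line segments of admissible paths.

The power sums of the characteristic values inside a small circle are such functions. Hence the characteristic values and their multiplicities do not change if we take $z=s$ and a piecewise polynomial $N$ with $N=n$ on $[0,n_1]$, where $n_1$ is arbitrary, and $N'=\mu$ for large $n$. Next apply the argument, for $\arg k$ near $\pi/3$, to matrix elements of $B^{-1}$ between functions supported in $n<n_1$, deforming $N$ to the identity on $n>n_1$. It shows that $B(k)^{-1}=R(k)$ on $n<n_1$. By continuation this holds in the whole sector.

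The residue of $2kB(k)^{-1}$ is symmetric. Its range is the generalized eigenspace, whose dimension is the multiplicity of the characteristic value. It remains to show that restriction to $n<n_1$ is injective on this space. Otherwise some eigenfunction $u\ne0$ vanishes for $n<n_0$, where $n_0>0$ is maximal.

In a thin collar around $n=n_0$, $u$ also solves the equation in which $N$ is replaced by the polynomial which represents it just above $n_0$. The Dirichlet problem in the collar is coercive. Let $\eta(n)$ be supported in the collar and equal to $1$ near $n_0$. The function $u(\cdot,n+t\eta(n))$ solves a coercive problem with fixed boundary values and coefficients analytic in $t$, so it is analytic in $t$ near $0$ (the parameter trick of Ref.~17). On a small neighbourhood of $n=n_0$ it vanishes for an interval of negative $t$, and hence for $t=0$. This contradicts the choice of $n_0$. $\Box$

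\medskip
{\bf d,} From now on $N=\mu n$. We enlarge $\Lambda$ slightly and consider any sequence of points $k_0$ with
\[
\omega=\Re k_0\to\infty,\qquad-\Lambda\omega^{1/3}\le\Im k_0\le1 .
\]
The variable $k$ ranges over $|k-k_0|<1$, and all estimates are uniform there. We put
\[
\eps=\omega^{-1/3},\qquad\ell=\eps\log\omega,\qquad\|u\|^2=\int(|\nabla u|^2+\omega^2|u|^2)\,dx .
\]
For an interval $I$ of a side, $\|u\|_I$ is this norm on the part of the strip above $I$. A quantity is {\em tempered} if it is $O(\omega^C)$ for some $C$, and {\em negligible} if it is $\negl$. A {\em quasi-solution} in a region is a tempered $u$, zero on $\partial\mathcal O$, for which $B(u,\cdot)$ is negligible on test functions supported in that region.

On a side of length $L$ take a smooth $\chi$, $0\le\chi\le1$, which is $0$ within $5\ell$ of the ends and $1$ farther than $6\ell$ from them. We choose the path
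\begin{equation}
z(s)=s-i\,\frac{\Im k_0}{\omega}\big(s-L\Theta(s)\big),\qquad
\Theta(s)=\frac{\int_0^s\chi\kappa^{2/3}}{\int_0^L\chi\kappa^{2/3}} .
\label{path}
\end{equation}
The construction does not depend on the end from which $s$ and $z$ are measured. Both $z-s$ and $z'-1$ are $O(\eps^2)$. Moreover $\Im(k_0z)=L\Theta\Im k_0$, and $z=(\bar k_0/\omega)s$ for $s\le5\ell$.

We need the classical creeping modes$^{18}$, and recall their construction. Measure $z$ from the end $e$ and put
\begin{gather*}
v^+_\sigma=e^{i\varphi_\sigma(z)}F(z,Y),\qquad F\sim\sum_{m\ge0}k^{-m/3}F_m,\qquad Y=(2\kappa(z))^{1/3}k^{2/3}N/\mu,\\
\varphi_\sigma=kz+2^{-1/3}\mu a_lk^{1/3}\int_0^z\kappa^{2/3}.
\end{gather*}
Let $\psi_l(Y)={\rm Ai}(Y-a_l)/{\rm Ai}'(-a_l)$. These functions form an orthonormal basis of Dirichlet eigenfunctions of $\mathcal A=-\partial_Y^2+Y$ on the half-line, and $\psi_l'(0)=1$. The Helmholtz equation gives $(\mathcal A-a_l)F_0=0$ and
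\[
\mu(2\kappa)^{2/3}(\mathcal A-a_l)F_m=-2i\Big(\partial_z+\frac{\kappa'}{3\kappa}Y\partial_Y\Big)F_{m-1}+\dots ,
\]
where the dots are differential expressions in $F_0,\dots,F_{m-2}$ with coefficients polynomial in $Y$.

For polynomials $P_1,P_2$ we have
\[
(\mathcal A-a_l)(P_1\psi_l+P_2\psi_l')=-\big(P_1''+2(Y-a_l)P_2'+P_2\big)\psi_l-(2P_1'+P_2'')\psi_l' .
\]
Eliminating $P_1$ leaves a triangular system with diagonal $1,3,5,\dots$. So $\mathcal A-a_l$ maps this class of functions onto itself. By Green's formula a solution vanishes at $Y=0$ exactly when the right-hand side is orthogonal to $\psi_l$. This condition is a linear first order equation in $z$ for the multiple of $\psi_l$ left free in $F_{m-1}$. We obtain $F_0=(2\kappa)^{1/6}\psi_l$, and all $F_m$ are holomorphic in one complex neighbourhood of $[0,L]$.

We truncate the series at an order which depends on $\omega$ and $l$ and tends to infinity sufficiently slowly. Then $v_\sigma^+$ is holomorphic in $(z,N,k)$ and vanishes for $N=0$. For $N=O(\omega^{-1/2})$, with $Y$ bounded or $|\arg Y|\le\pi/6$, it satisfies the Helmholtz equation up to $e^{i\varphi_\sigma-|Y|}\negl$. We restrict it to $z=z(s)$, $N=\mu n$, and cut it off at $n\sim\omega^{-1/2}$, which adds an error negligible relative to $e^{i\varphi_\sigma}$. The mode arriving at $e$ is defined by
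\begin{equation}
v^-_\sigma=e^{-i\Phi_\sigma}v^+_{\bar\sigma}.
\label{vminus}
\end{equation}

The {\em weight} of $v=v^\pm_\sigma$ is $E_v(s)=|e^{\pm i\varphi_\sigma(z(s))}|$. By (\ref{path}),
\begin{equation}
\log E_{v_\sigma^\pm}(s)=\mp\Theta(s)\Im\Phi_\sigma(k_0)+O(\log\omega).
\label{mono}
\end{equation}
Thus every weight is monotone along the whole side, up to a tempered factor. This is the purpose of the path (\ref{path}).

For two functions on a strip define the Wronskian
\[
W(u,v)(s)=\int_0^\infty\frac{\mu}{z'J}(u_sv-uv_s)\,dn .
\]
For a Lipschitz cutoff $\chi(s)$,
\begin{equation}
B(u,\chi v)-B(\chi u,v)=\int\chi'\,W(u,v)\,ds .
\label{green}
\end{equation}
If $u$ is a quasi-solution above $I$ and $v$ is a mode, this bounds $dW/ds$ in $H^{-1}(I)$. Hence
\begin{equation}
W(u,v)={\rm const}+\negl\sup_IE_v\qquad\mbox{in }L^2(I).
\label{cons}
\end{equation}

The Wronskian of two modes is the product of their exponentials and of an asymptotic series in $k^{-1/3}$. Its derivative is negligible relative to these exponentials. Unless the two phases add up to a constant, the derivative of their sum is at least $c\,\omega^{1/3}$ in modulus, and the coefficients of the series vanish one after another. So the modes are biorthogonal, up to errors negligible relative to the product of their weights. In the remaining case $W(v_\sigma^+,v_\sigma^-)=2i\mu k^{1/3}(1+O(\eps))$. Multiplying one of $v^+_\sigma,v^+_{\bar\sigma}$ by a constant $1+O(\eps)$, holomorphic in $k$, we arrange that
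\[
W(v_\sigma^+,v_\sigma^-)=W_0+\negl,\qquad W_0=2i\mu k^{1/3}.
\]
The outgoing and incoming amplitudes of $u$ are
\begin{equation}
b^\pm_\sigma(u)=\pm W_0^{-1}\langle W(u,v_\sigma^\mp)\rangle,
\end{equation}
where the brackets denote the mean over $0<s<\eps$, with $s$ measured from $e$.

\medskip
{\bf e,} Away from the edges, a quasi-solution is controlled by its Wronskians with the modes.

\medskip
\noindent{\bf Lemma 2.} {\em For each $N_0$ there is an $M$ with the following property. Let $u$ be a quasi-solution above $I$, and let $W(u,v)/E_v$ be negligible in $L^2(I)$ for the $2M$ modes with $l\le M$. Let $I'$ be the part of $I$ at distance at least $\ell$ from its end points. Then $\|u\|_{I'}\le\omega^{-N_0}\|u\|_I+\negl$.}

\smallskip
\noindent{\em Proof.} Let $I_1\subset I_2\subset I_3\subset I$ be intervals, each obtained from the previous one by adding a length $\eps$ on both sides. We omit negligible terms, and $C$ denotes constants independent of $M$.

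Test the equation with $\chi^2\bar u$, where $\chi=1$ on $I_2$, $\chi=0$ outside $I_3$, and $|\chi'|\le C/\eps=C\eps^2\omega$. The term containing $\chi'$ is $O(\eps^2)\|u\|_{I_3}^2$. So is the error made by replacing $z$ by $s$ and $k$ by $\omega$. After this replacement and division by $\mu$, the coefficients in (\ref{B}) are $\mu^{-2}J$, $1/J$ and $-\omega^2J$, with $J=1+\mu\kappa n$. Their imaginary parts are all nonpositive, and we obtain
\begin{equation}
\int_{I_2}\!\int(|u_n|^2+\omega^2n|u|^2)\,dn\,ds\le C\eps^2\|u\|^2_{I_3}.
\label{airy}
\end{equation}
The real part of the undivided identity, with a cutoff between $I_1$ and $I_2$, gives
\begin{equation}
\|u\|_{I_1}^2\le C\omega^2\int_{I_2}\!\int(1+n)|u|^2\,dn\,ds+C\eps^2\|u\|^2_{I_3}.
\label{cacc}
\end{equation}

Expand $u(s,\cdot)$ in the functions $\psi_l(Y_0)$, where $Y_0=(2\kappa(s))^{1/3}\omega^{2/3}n$. They are eigenfunctions of $-\partial_n^2+2\kappa\omega^2n$ with eigenvalues $a_l(2\kappa)^{2/3}\eps^2\omega^2$. By (\ref{airy}), the terms $l>M$ contribute at most $Ca_{M+1}^{-1}\|u\|_{I_3}^2$ to $\omega^2\int_{I_2}\int|u|^2$.

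For $l\le M$ the form of the modes gives
\[
e^{\mp i\varphi_\sigma}W(u,v^\pm_\sigma)=\mu(2\kappa)^{1/6}\int(u_s\mp i\omega u)\,\psi_l(Y_0)\,dn+r_\pm ,
\]
with $\|r_\pm\|_{L^2(I_2)}\le C_l\,\eps\,\|u\|_{I_2}\sup_s\|\psi_l(Y_0)\|_{L^2(dn)}$. Both left-hand sides are negligible. Subtracting the two relations shows that the terms $l\le M$ contribute at most $C_M\eps^2\|u\|_{I_3}^2$. Together with (\ref{airy}) and (\ref{cacc}) this yields
\[
\|u\|^2_{I_1}\le(Ca_{M+1}^{-1}+C_M\eps^2)\,\|u\|^2_{I_3}.
\]
Starting from $I'$, the inequality can be iterated $\lfloor\frac12\log\omega\rfloor$ times. Since $a_{M+1}\to\infty$, the lemma follows. $\Box$

\medskip
{\bf f,} Near an edge we use a model problem. Its domain is the fan together with the parts $s<s_0$ of the two adjacent strips, where $s_0$ is small and fixed. It has Dirichlet conditions on its whole boundary, and its path is $z=(\bar k_0/\omega)s$. Its form $B_c$ agrees with $B$ for $s<5\ell$.

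In the model $z'=\bar k_0/\omega$ is constant and $\Im(kz')^2=O(\omega)$. We use the inequality $\int(|h_n|^2+\omega^2n|h|^2)dn\ge c\,\omega^{4/3}\int|h|^2dn$ to absorb this $O(\omega)$ term. The signs of the coefficients then give
\begin{equation}
-\Im\Big[\frac{z'}{\mu}B_c(h,\bar h)\Big]\ge c\,\|h\|^2_{\rm fan}+c\sum_{\rm strips}\iint(|h_n|^2+\omega^2n|h|^2)\,dn\,ds .
\label{coer}
\end{equation}
Combined with the real part of $B_c$, this gives $|B_c(h,\bar h)|\ge c\,\eps^2\|h\|^2$. Hence $B_c^{-1}$ exists and is tempered.

In the model, the weight of $v^+_\sigma$ is $\exp(-2^{-4/3}\sqrt3\,a_l\,\omega^{1/3}\int_0^s\kappa^{2/3}+O(1))$. It decreases, and it is negligible near $s_0$. By (\ref{cons}), if $h$ is a quasi-solution of the model on $s_1<s<s_0$, with $s_1\le\ell$, then
\begin{equation}
W(h,v^+_\sigma)=\negl\quad\mbox{on }(s_1,s_0),\mbox{ for every }l.
\label{out}
\end{equation}

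\medskip
\noindent{\bf Lemma 3.} {\em Let $u$ be a quasi-solution in a fan and the adjacent zones $s<5\ell$. If $b_\sigma^-(u)$ is negligible for every channel at this edge, then $u$ is negligible in the fan and for $s<\ell$.}

\smallskip
\noindent{\em Proof.} Let $g(w)$ be the energy scalar product of $w$ with $u$ over the smaller region, and let $h=B_c^{-1}g$. We must show that $g(u)$ is negligible.

On each of the two strips put $h_M=\sum_{l\le M}c_lv^+_{e,l}$, where $c_l$ is the mean of $W(h,v^-_{e,l})/W_0$ over $(\ell,\ell+\eps)$. The $c_l$ are tempered. The weights of $v_{e,l}^+$ and $v_{e,l}^-$ are reciprocal and the former decreases, so $\|h_M\|_{(\ell,5\ell)}\le C_M\omega^C$ with $C$ independent of $M$. By (\ref{cons}), (\ref{out}) and biorthogonality, Lemma 2 applies to $h-h_M$ on $(\ell,5\ell)$. For any $N_0$ we can therefore choose $M$ so that $\|h-h_M\|_{(2\ell,4\ell)}=O(\omega^{-N_0})$.

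Take $\chi=1$ in the fan and for $s<2\ell$, and $\chi=0$ for $s>4\ell$. By (\ref{green}),
\[
g(u)=B(h,\chi u)=\sum_{\rm strips}\int\chi'\,W(h,u)\,ds+\negl .
\]
Here $W(h_M,u)$ is negligible by the hypothesis and (\ref{cons}). The rest is $O(\omega^{C-N_0})$, and $N_0$ is arbitrary. $\Box$

\medskip
We now construct the wave scattered by the edge when $v=v^-_\sigma$ arrives. Measure $\theta$ from the face $e$, and continue $v$ into the fan by evaluating it at the complex point $\mu n(\cos\theta,\sin\theta)$. The normal coordinates of this point are
\[
z=\mu n\cos\theta\,(1+O(n)),\qquad N=\mu n\sin\theta\,(1+O(n)).
\]
For $\pi/2\le\theta\le\pi/2+\delta/8$ the variable $Y$ is nearly real, and $|e^{-i\varphi_\sigma}|\le e^{-c\,\omega n|\cos\theta|}$. The values and conormal derivatives match across $\theta=\pi/2$, because both sides are restrictions of one holomorphic function.

Let $\chi_e(\theta)$ be smooth, equal to $1$ near $\pi/2$, and $0$ beyond $\pi/2+\delta/8$. Extend it by $1$ to the strip of $e$ and by $0$ to the other strip. For $s<5\ell$ we then have, up to a negligible functional,
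\begin{equation}
B(\chi_ev,w)=f[v](w):=\iint\chi_e'(\theta)\,(vw_\theta-wv_\theta)\,\frac{dn}{n}\,d\theta .
\label{f}
\end{equation}
Therefore
\[
\Psi[v]=\chi_ev-B_c^{-1}f[v]
\]
is a quasi-solution there. By (\ref{out}), the incoming amplitudes of $\Psi[v^-_\sigma]$ are $\delta_{\sigma\sigma'}+\negl$. Let $S_{\sigma'\sigma}=b^+_{\sigma'}(\Psi[v_\sigma^-])$, and let $S_{\sigma'\sigma}=0$ for channels at different edges. Apply (\ref{green}) to $\Psi[v_\sigma^-]$ and $\chi_{e'}v^-_{\sigma'}$, with a cutoff which is $1$ in the fan and falls linearly to $0$ over $0<s<\eps$. This gives
\begin{equation}
S_{\sigma'\sigma}=W_0^{-1}\,f[v^-_{\sigma'}]\big(\Psi[v^-_\sigma]\big)+\negl .
\label{S}
\end{equation}
The right-hand side tests the field only on the scale of a wavelength around the edge.

\medskip
{\bf g,} The next statement describes $S$ accurately enough to retain its minors.

\medskip
\noindent{\bf Lemma 4.} {\em On the channels with $l\le p$ we have $S=\mathcal L(\G+o(1))\mathcal L^T$. The matrix $\mathcal L$ is tempered, does not mix different ends, is lower triangular in $l$, and has diagonal entries $d_\sigma(1+o(1))$.}

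\smallskip
\noindent{\em Proof.} On the scale of a wavelength all incoming modes at one end are asymptotically proportional. We separate them by taking divided differences. Put $X=kz$, $Z=kN$ and $\zeta=-i\mu q_e^2X/2$. The form of the modes shows that
\[
\partial_Zv^-_{e,l}\big|_{Z=0}=-i\,c_e\,e^{-iX}\mathcal E_l(\zeta),\qquad c_e=i(2\kappa_e)^{1/6}q_e/\mu,
\]
where $\mathcal E_l(\zeta)\to e^{a_l\zeta}$ locally uniformly. The $a_l$ are distinct, so the Vandermonde system provides numbers $c_{lm}$, $m\le l$, with
\[
\sum_{m\le l}c_{lm}\mathcal E_m(\zeta)=\frac{\zeta^{l-1}}{(l-1)!}+O(\zeta^l).
\]
They converge, and $1/c_{ll}\to\prod_{m<l}(a_l-a_m)$. Define
\begin{equation}
U_{e,l}=c_e^{-1}(-\mu q_e^2)^{1-l}\sum_{m\le l}c_{lm}\,v^-_{e,m}.
\label{U}
\end{equation}

We compare $U_{e,l}$ with the solutions $V_l$ for a flat wall, defined by
\[
V(\alpha)=e^{-iX\cos\alpha}\sinh(-iZ\sin\alpha)=\sin\alpha\sum_{l\ge1}(2-2\cos\alpha)^{l-1}V_l .
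\]
Each $e^{iX}V_l$ is a polynomial. On $Z=0$ we have $V_l=0$ and $\partial_ZV_l=-ie^{-iX}(iX/2)^{l-1}/(l-1)!$. By construction, the Taylor coefficients of the Cauchy data of $U_{e,l}$ converge to those of $V_l$. The Helmholtz equation determines the other Taylor coefficients recursively. Its coefficients in $(X,Z)$ tend to the flat ones and its residual is negligible. Hence every Taylor coefficient of $U_{e,l}$ at the edge converges to that of $V_l$.

The function $e^{iX}U_{e,l}$ is holomorphic and tempered for $|X|,|Z|\le\omega^{1/3}$. By Cauchy's estimates, its Taylor terms above a sufficiently large fixed degree add up to $o(1)$ on $|X|,|Z|\le\omega^{1/6}$. Put $r=\omega n$. On the support of $\chi_e'$ the modes contain the factor $e^{-cr}$, so the range $r\ge c\,\omega^{1/6}$ is negligible. On this support, therefore, $U_{e,l}$ and $\partial_\theta U_{e,l}$ are bounded by $Cre^{-cr}$. They converge to $V_l$ and $\partial_\theta V_l$, taken at $(X,Z)=\mu r(\cos\theta,\sin\theta)$.

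Magnify all lengths by $\omega$. The functional (\ref{f}) has a bounded coefficient in front of $\nabla w$ and a coefficient $O(1/r)$ in front of $w$, both exponentially decreasing. By Sobolev's inequality, $f[U_{e,l}]\to f_\infty:=f[V_l]$ in the dual of $H^1({\rm fan})$.

Next we find the limit of $h=B_c^{-1}f[U_{e,l}]$. Let $(x,y)=\omega(s,n)$. By (\ref{coer}), $h$ is bounded in $H^1({\rm fan})$ and $h_y$ is bounded in $L^2$ of the strips. The Dirichlet condition and the equation then bound $h$ in $H^1$ of every bounded set. Let $h_\infty$ be a weak limit. It lives on the wedge of opening $\beta$ formed by the fan and two quarter planes. In each quarter plane it satisfies
\[
h_{xx}+h+\mu^{-2}h_{yy}=0,\qquad h_y\in L^2 .
\]
Extend it oddly in $y$. Its trace $h_0$ on $x=0$ is in $H^{1/2}(\mathbb R)$. The condition $h_y\in L^2$ excludes the growing solution of the Fourier transformed equation, so
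\[
\hat h_\infty(x,\eta)=\hat h_0(\eta)\,e^{ix\sqrt{1+\mu\eta^2}} .
\]

By Green's formula, the quarter plane therefore contributes to the limiting form a boundary term on $x=0$ with the Fourier multiplier
\[
-i\mu\sqrt{1+\mu\eta^2}=\sqrt{\eta^2-\mu^2}.
\]
This is also the Dirichlet-to-Neumann multiplier of $-\nabla^2-\mu^2$. Both the multiplier and $-\mu^2$ have positive real part, so the resulting problem in the fan has at most one solution. Consequently, in the fan, $h_\infty$ equals the solution $g\in H^1_0$ of $(-\nabla^2-\mu^2)g=f_\infty$ in the ordinary real wedge. Thus $h\to g$ weakly in $H^1({\rm fan})$, which is enough to pass to the limit in (\ref{S}).

It remains to compute the wedge quantity
\[
\mathcal I(\alpha,\alpha')=f[V(\alpha')]\big(\chi_eV(\alpha)-g\big).
\]
Here $g$ has the source $f[V(\alpha)]$, and $V(\alpha')$ refers to the face $e'$. The quantity is holomorphic in $\alpha,\alpha'$ near $0$, so we may take these real. With $\lambda=-i\mu$ the operator is $-\nabla^2+\lambda^2$, and $V(\alpha)$ depends on $r$ through $\lambda r$. As a function of $\lambda$, $\mathcal I$ is holomorphic for $|\arg\lambda|<\pi/4$. By scaling it is constant for $\lambda>0$. We may therefore take $\lambda=1$, and then $V(\alpha)=\frac12(e^{r\cos(\theta-\alpha)}-e^{r\cos(\theta+\alpha)})$.

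We use the Kontorovich-Lebedev transform$^{19}$, $u(r)=\frac2\pi\int_0^\infty K_{i\tau}(r)\tilde u(\tau)d\tau$. It turns $-(r\partial_r)^2+r^2$ on $L^2(dr/r)$ into multiplication by $\tau^2$, and
\[
\int_0^\infty uw\,\frac{dr}r=2\int_0^\infty\frac{\tilde u\tilde w\,d\tau}{\tau\sinh\pi\tau},\qquad
e^{-r\cos\vartheta}=\frac2\pi\int_0^\infty K_{i\tau}(r)\cosh\tau\vartheta\,d\tau\quad(|\vartheta|<\tfrac\pi2).
\]
On the support of $\chi_e'$ this gives $\tilde V=\sinh\tau\alpha\,\sinh\tau(\pi-\theta)$. Define $\tilde V$ by this formula for all $\theta$. Then $\tilde\Psi=\chi_e\tilde V-\tilde g$ solves $\tilde\Psi_{\theta\theta}=\tau^2\tilde\Psi$, and $\tilde g$ vanishes at $\theta=0$ and $\theta=\beta$. Hence
\[
\tilde\Psi=\sinh\tau\alpha\,\sinh\tau\pi\,\frac{\sinh\tau(\beta-\theta)}{\sinh\tau\beta}.
\]
The transform $\tilde V_*$ of $V(\alpha')$ is $\sinh\tau\alpha'\sinh\tau(\pi-\theta)$ if $e'=e$, and $\sinh\tau\alpha'\sinh\tau(\pi-\beta+\theta)$ otherwise. In these two cases, respectively,
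\[
\tilde V_*\,\partial_\theta\tilde\Psi-\tilde\Psi\,\partial_\theta\tilde V_*=\pm\,\tau\sinh\tau\pi\,\sinh\tau\alpha\,\sinh\tau\alpha'\,\Gamma_{ee'},\qquad\int\partial_\theta\chi_{e'}\,d\theta=\mp1 .
\]
In both cases
\[
\mathcal I=-2\int_0^\infty\sinh\tau\alpha\,\sinh\tau\alpha'\,\Gamma_{ee'}\,d\tau .
\]

Write $\sinh\tau\alpha/\sin\alpha=\sum_l(2-2\cos\alpha)^{l-1}\pi_l(\tau)$. Then $\pi_l$ is an odd polynomial with leading term $\tau^{2l-1}/(2l-1)!$, and we have shown that
\[
f[U_{e',m}]\big(\Psi[U_{e,l}]\big)\to-2\int_0^\infty\pi_l\,\pi_m\,\Gamma_{ee'}\,d\tau .
\]
Now invert the triangular relation (\ref{U}), expand the $\pi_l$ in monomials, and insert the result in (\ref{S}). Since $-2c_ec_{e'}/W_0=2i\sqrt{\kappa_e\kappa_{e'}}/k$, we obtain the stated factorization with the diagonal (\ref{d}). The negligible error is absorbed because $\mathcal L^{-1}$ is tempered. $\Box$

\medskip
{\bf h,} We now join the sides and the edges. Put $D_\sigma=\max(1,|e^{i\Phi_\sigma(k_0)}|)$. By (\ref{mono}), this is the largest value of the weight of $v_\sigma^+$, up to a tempered factor. For $l\le p$ define the functional
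\[
\mathcal F_\sigma(w)=-D_\sigma\times\mbox{mean of }W(v_\sigma^-,w)\mbox{ over }I_\sigma .
\]
Here $s$ is measured from $e$. The interval $I_\sigma$ has length $\eps$ and lies at distance $6\ell$ from $e$ if $D_\sigma=1$, and at distance $6\ell$ from $\bar e$ otherwise. By (\ref{mono}), $\mathcal F_\sigma$ is tempered. By biorthogonality, $\mathcal F_\sigma(v^+_{\sigma'})=W_0D_{\sigma'}(\delta_{\sigma\sigma'}+\negl)$ for every channel $\sigma'$.

Consider the Grushin problem for the unknowns $(u,c)$,
\begin{equation}
B(k)u+\sum_{\sigma:\,l\le p}c_\sigma\mathcal F_\sigma=f,\qquad b_\sigma^-(u)=\xi_\sigma\quad(l\le p).
\label{gru}
\end{equation}
It is holomorphic in $k$ and has index zero. Suppose that $u$ and $c$ are tempered and $f$ is negligible. Apply (\ref{green}) with $v=v_\sigma^+$ and a cutoff which rises linearly over the first length $\eps$ of the side and falls linearly over the last. With (\ref{vminus}) we find
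\begin{equation}
c_\sigma=D_\sigma^{-1}\big(b_\sigma^-(u)-e^{i\Phi_\sigma}b^+_{\bar\sigma}(u)\big)+\negl .
\label{jump}
\end{equation}
For $l>p$ the same relation holds with $c_\sigma=0$. In that case $e^{i\Phi_\sigma}$ is negligible, because $\Lambda<\gamma_{j,p+1}$. So all incoming amplitudes with $l>p$ are negligible.

We claim that (\ref{gru}) has a tempered inverse. Otherwise, along a subsequence, there would be solutions with $\|u\|+|c|=1$ and negligible data $f,\xi$. All incoming amplitudes would then be negligible. By Lemma 3, $u$ would be negligible in the fans and within $\ell$ of the ends. By (\ref{jump}), $c$ would be negligible, so $u$ would be a quasi-solution on each whole side.

For any mode $v$, apply (\ref{cons}) between a given position and the end where $E_v$ is smaller. Since $u$ is negligible near that end, (\ref{mono}) shows that $W(u,v)/E_v$ is negligible along the side. Lemma 2 now makes $u$ negligible everywhere. This contradiction proves the claim.

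Let $c=E(k)\xi$ be the solution of (\ref{gru}) with $f=0$. At each edge, Lemma 3 applies to $u-\sum\xi_\sigma\Psi[v_\sigma^-]$, where the sum is over the channels at that edge. It gives $b^+(u)=S\xi+\negl$. Then (\ref{jump}) yields
\begin{equation}
E_{\sigma\sigma'}=D_\sigma^{-1}\big(\delta_{\sigma\sigma'}-e^{i\Phi_\sigma}S_{\bar\sigma\sigma'}\big)+\negl .
\label{E}
\end{equation}
By step {\bf c}, the resonances in $|k-k_0|<1$ are exactly the zeros of $\det E$, with multiplicity.

\medskip
{\bf i,} Finally we compare $\det E$ with $\Delta_p$. For a set $\Sigma$ of channels put $t_\Sigma=\prod_{\sigma\in\Sigma}t_\sigma$ and $\G_\Sigma=\det(\G_{\bar\sigma\sigma'})_{\sigma,\sigma'\in\Sigma}$. Then
\begin{equation}
\Delta_p=\sum_\Sigma(-1)^{|\Sigma|}\,t_\Sigma\,\G_\Sigma .
\label{minors}
\end{equation}
Let $\mathcal M=\prod_\sigma\max(1,|t_\sigma(k_0)|)$. The ratio of $\mathcal M$ to $\prod_\sigma D_\sigma$ is tempered, and so is its inverse.

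Expand $\det(\delta_{\sigma\sigma'}-e^{i\Phi_\sigma}S_{\bar\sigma\sigma'})$ in the same way. Call $\Sigma$ {\em initial} if with $(e,l)$ it contains all $(e,m)$, $m<l$. Lowering a mode number increases $|e^{i\Phi_\sigma}|$ by a factor of at least $\exp(c\,\omega^{1/3})$. In both expansions, the sets which are not initial therefore contribute $\mathcal M\,\negl$. For an initial set, Lemma 4 and the triangular form of $\mathcal L$ show that the term is $(-1)^{|\Sigma|}t_\Sigma(\G_\Sigma+o(1))$. Hence
\begin{equation}
\Big(\prod_\sigma D_\sigma\Big)\det E(k)=\Delta_p(k)+o(\mathcal M).
\label{compare}
\end{equation}

Pass to a subsequence along which each $t_\sigma(k_0)$ tends to $0$, to $\infty$, or to a finite nonzero limit. Let $\Sigma_\infty$ be the set of channels with limit $\infty$, and let $\Sigma_1\supset\Sigma_\infty$ be the set with limit other than $0$. Both sets are initial and invariant under $\sigma\mapsto\bar\sigma$. For such a set, $\G_\Sigma$ is $(-1)^{|\Sigma|/2}$ times a product of minors $H$, one for each edge. It is nonzero by (\ref{H}).

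We have $t_\sigma(k_0+\zeta)/t_\sigma(k_0)\to e^{iL_j\zeta}$. Along a further subsequence, therefore,
\begin{equation}
\mathcal M^{-1}\Delta_p(k_0+\zeta)\to\sum_{\Sigma_\infty\subset\Sigma\subset\Sigma_1}C_\Sigma\,e^{iL_\Sigma\zeta}
\label{limit}
\end{equation}
locally uniformly in $\zeta\in\mathbb C$, where $L_\Sigma$ is the sum of the side lengths of the channels in $\Sigma$. The smallest exponent belongs to $\Sigma_\infty$ alone and the largest to $\Sigma_1$ alone. Their coefficients are nonzero, so the limit does not vanish identically.

The sequence $k_0$ was arbitrary. It follows that the number of zeros of $\Delta_p$ in $|k-k_0|\le1/2$ is uniformly bounded, so the components of $Z_\varrho$ have diameter $O(\varrho)$. It also follows that $|\Delta_p|\ge c_\varrho\mathcal M$ in this disk outside $Z_\varrho$, for large $\omega$. Rouch\'e's theorem and (\ref{compare}) now give the asserted correspondence between resonances and zeros.

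If $\Sigma_1=\Sigma_\infty$, the limit (\ref{limit}) is a single exponential and has no zeros. Otherwise it contains at least two different exponentials, and it has zeros by Hadamard's factorization theorem. So $k_0$ stays at a bounded distance from the zeros exactly when some $|t_\sigma(k_0)|$ stays between positive constants. By (\ref{d}), $|t_\sigma|$ is a constant multiple of $|k|^{-(4l-1)/3}|e^{i\Phi_\sigma}|$. This gives (\ref{curves}) and completes the proof of the Theorem. $\Box$

\medskip
When the strings are separated, the determinant reduces to a quantization rule for a single side. Let $Q\ge2$, and suppose that $\gamma_{j,l}$ differs from all $\gamma_{j',m}$ with $j'\ne j$. For an end $e$ of the side $j$, let $m_e$ be the number of modes of the neighbouring side $j'$ with $\gamma_{j',m}<\gamma_{j,l}$. Near the curve (\ref{curves}) we have $\Sigma_1=\Sigma_\infty\cup\{\sigma,\bar\sigma\}$. The two intermediate sets have $\G_\Sigma=0$, because one edge block then has more columns than rows. The resonances of this string are thus simple at high energy, and are given up to $o(1)$ by
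\begin{equation}
t_\sigma(k)^2\,\frac{H_e(l,m_e)}{H_e(l-1,m_e)}\,\frac{H_{\bar e}(l,m_{\bar e})}{H_{\bar e}(l-1,m_{\bar e})}=1 ,
\end{equation}
where $H_e$ denotes the minors for the edge at $e$. Their spacing tends to $\pi/L_j$. The effective reflection coefficient of the $l$-th mode is of order $k^{-(4l-1)/3}$, although every entry of $S$ at an edge is of order $k^{-1}$.

As an example in which the sides are strongly coupled, take the lens formed by the intersection of two disks of radius $a$. Each side has length $(\pi-\delta)a$. For $p=1$ the reflection and transmission entries of (\ref{G}) are
\[
\G_R=\frac{\nu^3\sin\pi\nu}{2(1-\cos\pi\nu)^2},\qquad \G_T=\frac{\nu^3\sin\pi\nu}{2(1+\cos\pi\nu)^2},
\]
and
\begin{gather*}
\Delta_1=\big(1-t^2(\G_T+\G_R)^2\big)\big(1-t^2(\G_T-\G_R)^2\big),\\
t=\frac{2i}{ka}\exp\Big(i(\pi-\delta)\big[ka+e^{i\pi/3}a_1(ka/2)^{1/3}\big]\Big).
\end{gather*}
At high energy the resonances of the lens nearest to the real axis are therefore given, up to $o(1)$, by the four series $t(\G_T+\G_R)=\pm1$ and $t(\G_T-\G_R)=\pm1$. The lens has no geometrical periodic orbit, so the Gutzwiller formula predicts none of them.

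The Theorem concerns Dirichlet conditions and a fixed obstacle. It gives no rate for the error $o(1)$, and it is not uniform as an edge flattens out. Indeed $\G_T\sim2/\delta^3$ for small $\delta$, so the transmission coefficient $2i\G_T/(ka)$ reaches order one at $\delta\sim(ka)^{-1/3}$. We expect the transition to the resonances of a smooth obstacle to take place on that scale.

\begin{center}
{\bf REFERENCES}
\end{center}
\begin{enumerate}
\small
\item M. C. Gutzwiller, J. Math. Phys. {\bf 12}, 343 (1971)
\item G. Vattay, A. Wirzba and P. E. Rosenqvist, {\em Inclusion of Diffraction Effects in the Gutzwiller Trace Formula}, arXiv preprint (August 1994); Phys. Rev. Lett. {\bf 73}, 2304 (1994)
\item J. B. Keller, J. Opt. Soc. Amer. {\bf 52}, 116 (1962)
\item A. Wirzba, Phys. Rep. {\bf 309}, 1 (1999)
\item V. B. Filippov and A. B. Zayaev, J. Soviet Math. {\bf 30}, 2395 (1985)
\item C. Bardos, G. Lebeau and J. Rauch, Invent. Math. {\bf 90}, 77 (1987)
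\item T. Harg\'e and G. Lebeau, Invent. Math. {\bf 118}, 161 (1994)
\item J. Sj\"ostrand and M. Zworski, Acta Math. {\bf 183}, 191 (1999); L. Jin, {\em Scattering resonances of convex obstacles for general boundary conditions}, arXiv:1401.4741
\item M. Sieber, N. Pavloff and C. Schmit, Phys. Rev. E {\bf 55}, 2279 (1997); E. Bogomolny, N. Pavloff and C. Schmit, Phys. Rev. E {\bf 61}, 3689 (2000)
\item L. Hillairet, J. Funct. Anal. {\bf 226}, 48 (2005); G. A. Ford and J. Wunsch, Adv. Math. {\bf 304}, 1330 (2017)
\item N. Burq, {\em P\^oles de diffusion engendr\'es par un coin}, Ast\'erisque {\bf 242} (1997)
\item L. Hillairet and J. Wunsch, {\em On resonances generated by conic diffraction}, Ann. Inst. Fourier {\bf 70} (2020), arXiv:1706.07869
\item N. C. Albertsen and P. L. Christiansen, SIAM J. Appl. Math. {\bf 34}, 398 (1978)
\item J. Sj\"ostrand and M. Zworski, Ann. Inst. Fourier {\bf 43}, 769 (1993); Ark. Mat. {\bf 33}, 135 (1995)
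\item S. Dyatlov and M. Zworski, {\em Mathematical Theory of Scattering Resonances} (American Mathematical Society, 2019), Appendix C
\item J. Aguilar and J. M. Combes, Commun. Math. Phys. {\bf 22}, 269 (1971)
\item S. B. Angenent, Proc. Roy. Soc. Edinburgh {\bf A115}, 91 (1990)
\item V. M. Babi\v c and V. S. Buldyrev, {\em Short-Wavelength Diffraction Theory} (Springer, Berlin, 1991)
\item N. N. Lebedev, {\em Special Functions and Their Applications} (Prentice-Hall, 1965); S. B. Yakubovich, {\em Index Transforms} (World Scientific, 1996)
\end{enumerate}

\end{document}
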